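\documentclass[11pt]{amsart}
\usepackage[text={475pt,660pt},centering]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\C}{\mathscr{C}_\infty}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pw}{\mathsf{e}}
\newcommand{\rt}{\widetilde{\rho}}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\cu}{\square}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\hat}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\cov}{Cov}
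\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Rayleigh scattering on percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish Rayleigh's law for the wave equation on supercritical percolation clusters in dimension $d\ge2$: the frequency distribution of a plane wave with small wave vector $\xi$ is asymptotically Lorentzian, with half-width $\gamma|\xi|^{d+1}$ for an explicit $\gamma>0$. Consequently, a wave of wavelength $\ep^{-1}$ has a deterministic description at times $o(\ep^{-d-1})$ and loses it at times of order $\ep^{-d-1}$. The disorder is not assumed to be weak, and uniformly elliptic i.i.d.\ conductances are included. The proof combines a renormalization of the cluster, resampling estimates on spatial averages in the manner of Dario~\cite{D}, and a resolvent method for weak disorder adapted from Black, Drogin and Hern\'andez~\cite{BDH}.
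\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and summary of the results}

Fix $d\ge2$ and $\lambda\in(0,1]$. Each bond $e$ of $\Zd$ carries a conductance $\a(e)\in\{0\}\cup[\lambda,1]$ and is called open if $\a(e)>0$. We assume that the conductances are i.i.d., that they are not almost surely constant, and that $\mathfrak p:=\P[\a(e)>0]$ exceeds the percolation threshold. The value $\mathfrak p=1$ is allowed. Let $\C$ be the infinite open cluster, $\rho$ its indicator function and $\theta:=\E[\rho(0)]$ its density. The operator
\[
Hu(x):=\sum_{y\sim x}\a(\{x,y\})\,(u(x)-u(y))
\]
on $\ell^2(\Zd)$ commutes with $\rho$. The subject of this article is the \emph{wave equation}
\begin{equation}\label{e.wave}
\partial_t^2u+Hu=0\quad\text{in }\C .
\end{equation}

Homogenization shows that long waves initially travel as in a uniform medium, with a speed $\sqrt D$, where $D$ is the diffusivity of the cluster (see~\eqref{e.IP}). Physics predicts that they are then slowly attenuated, at a rate proportional to the power $d+1$ of the frequency. This is the law found by Rayleigh~\cite{Ra} for light in the atmosphere; see~\cite{Kl} for lattice waves and~\cite{NYO} for percolation networks. It is usually derived by treating the disorder as weak or dilute. We prove it without any such assumption.

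To state the result, write $\pw_\xi(x):=e^{i\xi\cdot x}$, and let $\nu_\xi$ be the spectral measure of this plane wave. It is the probability measure on $[0,4d]$ such that, for each polynomial $F$,
\[
\int F\,d\nu_\xi=\E\big[(F(H)\pw_\xi)(0)\,\big|\,0\in\C\big].
\]
Let $\Lambda_\xi$ be a random variable of law $\nu_\xi$, and let $\omega(\xi)$ be the smallest median of the frequency $\sqrt{\Lambda_\xi}$.

\begin{theorem}[Rayleigh's law]\label{t.line}
There is a constant $\gamma\in(0,\infty)$, given by~\eqref{e.gamma} below, such that, as $\xi\to0$, one has $\omega(\xi)/|\xi|\to\sqrt D$ and
\[
\frac{\sqrt{\Lambda_\xi}-\omega(\xi)}{\gamma|\xi|^{d+1}}\quad\text{converges in law to the Cauchy distribution}\quad\frac{ds}{\pi(1+s^2)} .
\]
\end{theorem}

This determines how long homogenization lasts. Let $f$ be a Schwartz function on $\R^d$ whose Fourier transform has compact support, and set $f_\ep(x):=\ep^{d/2}f(\ep x)$. The function $u_\ep(t):=e^{-it\sqrt H}\rho f_\ep$ solves~\eqref{e.wave}. When $f$ is real, its real part is the solution started at rest from $\rho f_\ep$. Let $\bar u_\ep(t)$ be the deterministic function on $\Zd$ with Fourier transform
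\[
\exp\big(-it\omega(\xi)-\gamma|\xi|^{d+1}t\big)\hat f_\ep(\xi).
\]

\begin{theorem}[The time horizon of homogenization]\label{t.time}
Let $t_\ep\ge0$ satisfy $\ep^{d+1}t_\ep\to\tau\in[0,\infty)$ as $\ep\to0$. Then $\|\theta^{-1}\E[u_\ep(t_\ep)]-\bar u_\ep(t_\ep)\|_{\ell^2}\to0$, and
\[
\lim_{\ep\to0}\E\|u_\ep(t_\ep)-\rho\bar u_\ep(t_\ep)\|_{\ell^2}^2
=\lim_{\ep\to0}\inf_{g}\E\|u_\ep(t_\ep)-\rho g\|_{\ell^2}^2
=\theta\int_{\R^d}\big(1-e^{-2\gamma\tau|k|^{d+1}}\big)|\hat f(k)|^2\frac{dk}{(2\pi)^d},
\]
where the infimum is over all deterministic $g\in\ell^2(\Zd)$.
\end{theorem}

The limit vanishes when $\tau=0$. When $\tau>0$ and $f\ne0$ it is positive, so that no deterministic effective equation describes the solution at these times.

In periodic media, homogenization of waves can be continued to long times by adding dispersive terms to the effective equation; see for instance~\cite{DLS}. For uniformly elliptic random media, the closest results are those of Benoit and Gloria~\cite{BG} and of Duerinckx, Gloria and Ruf~\cite{DGR}. They rest on expansions in higher-order correctors. These correctors are stationary only up to an order close to $d/2$, and the times reached are at most of order $\ep^{-1-d/2}$ in our units. Measured in periods of the wave, Theorem~\ref{t.time} replaces $\ep^{-d/2}$ by $\ep^{-d}$, shows that this scale is optimal, and identifies the averaged wave on it. In one dimension and in layered media, the attenuation of a pulse is well understood by one-dimensional methods~\cite{FGPS}.

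A second body of work treats weak disorder at a fixed wavelength. Kinetic limits were obtained in that regime by Spohn~\cite{Sp} and by Erd\H{o}s and Yau~\cite{EY} for the Schr\"odinger equation, and by Lukkarinen and Spohn~\cite{LS} for lattice waves. Black, Drogin and Hern\'andez~\cite{BDH} later introduced an approach to the Anderson model which avoids diagrammatic expansions. All these results need a small coupling constant, which~\eqref{e.wave} does not have. As far as we know, Theorems~\ref{t.line} and~\ref{t.time} are new even when $\mathfrak p=1$.

Our strategy is to produce the small constant by averaging. In~\cite{D}, Dario proved that averages at scale $L$ of the gradient of the corrector on $\C$ have size $L^{-d/2}$. His argument resamples one bond, controls the effect by renormalization and large-scale regularity, and concludes with an inequality of Efron--Stein type. The use of concentration in homogenization goes back to Naddaf and Spencer~\cite{NS} and to Gloria and Otto~\cite{GO}. We apply this argument to spatial averages of a Helmholtz resolvent, with $L$ comparable to the wavelength, after adding a penalization which makes this resolvent local. The penalization is of the kind used in block-spin renormalization~\cite{Bal}, and it can be undone by an exact identity. The outcome is a new random operator on the lattice of blocks, whose disorder has strength $L^{-d/2}$. We compute the covariance of this disorder and then treat the new operator as a weakly disordered one. For the last step we adapt the scheme of~\cite{BDH} to perturbations which are dependent, non-Gaussian and non-diagonal.

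We do not obtain a rate in Theorem~\ref{t.line} or an expansion of $\omega(\xi)$. We also leave open the description of the scattered part of the wave, whose energy we expect to follow a radiative transfer equation.

\subsection{Notation and conventions}

\subsubsection{Functions}
We use the supremum norm for positions and the Euclidean norm for wave vectors. We write $B_r(x)$ for the ball of radius $r$ around $x$, $B_r:=B_r(0)$ and $\la x\ra:=1+|x|$. The canonical basis is $\mathfrak e_1,\dots,\mathfrak e_d$, and $b_l:=\{0,\mathfrak e_l\}$. For a bond $e=\{x,x+\mathfrak e_l\}$ we set $x_e:=x$ and $\nabla u(e):=u(x+\mathfrak e_l)-u(x)$. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $\ell^2$ (or to the operator norm on $\ell^2$), and $\|X\|_p:=\E[|X|^p]^{1/p}$. Fourier transforms are taken with the factor $e^{-ik\cdot x}$.

\subsubsection{Stationary operators}
Consider a stationary random operator $A$ on $\ell^2(\Zd)$ such that $|A(x,y)|$ is bounded by a deterministic summable function of $x-y$. Its \emph{symbol} is $\hat A(k):=\E[(A\pw_k)(0)]$. We identify a deterministic convolution operator with its symbol. A \emph{Bloch field} $\psi$ is the product of $\pw_k$ and a stationary field, and we set $\|\psi\|_*:=\|\psi(0)\|_2$. Applying $A$ to $\psi\indc_{B_r}$, dividing by the volume and letting $r\to\infty$ gives
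\begin{equation}\label{e.bloch}
\|A\psi\|_*\le(\operatorname{ess\,sup}\|A\|)\,\|\psi\|_* .
\end{equation}
In particular $H$ is a bounded self-adjoint operator on Bloch fields, and $\nu_\xi$ is the spectral measure of the unit vector $\theta^{-1/2}\rho\pw_\xi$. By polynomial approximation, for continuous $F$,
\begin{equation}\label{e.mult}
\E[\rho F(H)]\text{ is the Fourier multiplier with symbol }\xi\mapsto\theta\int F\,d\nu_\xi .
\end{equation}
We also use the Combes--Thomas bound. If $A$ is self-adjoint, has range $r$ and satisfies $\sum_y|A(x,y)|\le K$, then for $0<\eta:=\Im w\le K$,
\begin{equation}\label{e.CT}
|(A-w)^{-1}(x,y)|\le2\eta^{-1}\exp\big(-c\eta|x-y|/(Kr)\big).
\end{equation}

\subsubsection{Constants}
Constants $c,C$ depend on $d$, on the law of the conductances and on any displayed subscripts. They may depend on a fixed spectral parameter $w$, but never on the scale $L$. A quantity is \emph{negligible} if it is $O(L^{-m})$ for every $m$.

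\subsection{Outline of the paper}
Section~\ref{s.prelim} recalls the results we need, defines $\gamma$ and states the result on weak disorder. Section~\ref{s.coarse} constructs the coarse-grained operator, and Section~\ref{s.fluct} estimates its fluctuations. The two theorems are proved in Section~\ref{s.proof}. Appendix~\ref{s.app} contains the proof of the result on weak disorder.

\section{Preliminaries}\label{s.prelim}

\subsection{Geometry of the cluster and regularity theory}

The first proposition gathers standard consequences of the renormalization of supercritical percolation; see~\cite{AP}, \cite[Section 2]{Ba} and \cite[Sections 2 and 3]{AD}.

\begin{proposition}\label{p.geom}
There are random variables $Y(x)\ge1$, with $\sup_x\|Y(x)\|_p<\infty$ for every $p<\infty$, such that the following hold.
\begin{enumerate}
\item[(i)] Two neighbors $x,y\in\C$ are joined by an open path of length at most $Y(x)$. A finite open cluster which contains $x$ or a neighbor of $x$ has at most $Y(x)$ vertices.
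\item[(ii)] For every $m$, with probability at least $1-C_mr^{-m}$, one has $|\C\cap[0,r)^d|\ge cr^d$ and, for all $u$,
\[
\sum_{x,y\in\C\cap B_r}|u(x)-u(y)|^2\le Cr^{d+2}\sum_{e\subseteq B_{Cr}}\a(e)|\nabla u(e)|^2 .
\]
\end{enumerate}
\end{proposition}

We use large-scale regularity through the heat kernel $p_t:=e^{-tH}$.

\begin{proposition}[{\cite[Theorems 1 and 3]{DG}}]\label{p.heat}
The variables $Y(x)$ can be chosen so that, for $x,y\in\C$, each open bond $e\ni x$ and $t\ge\max(4Y(x)^2,|x-y|)$,
\[
p_t(x,x)\le Ct^{-d/2},\qquad|\nabla p_t(e,y)|\le CY(x)^{d/2}t^{-(d+1)/2}e^{-|x-y|^2/(Ct)} .
\]
\end{proposition}

In every environment, conjugation by exponential weights gives
\begin{equation}\label{e.davies}
p_t(x,y)\le e^{-c|x-y|}\quad\text{for }|x-y|\ge t .
\end{equation}
Also $\|p_t(x,\cdot)\|^2=p_{2t}(x,x)$ and $\|p_t(x,\cdot)\|_{\ell^1}=1$. After replacing $Y$ by $CY^C$, we therefore have, for $x\in\C$, each open bond $e\ni x$ and all $t>0$,
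\begin{equation}\label{e.heat}
t^{d/4}\|p_t(x,\cdot)\|+t^{d/4+1/2}\|\nabla p_t(e,\cdot)\|+t^{1/2}\|\nabla p_t(e,\cdot)\|_{\ell^1}\le Y(x).
\end{equation}

\subsection{The corrector}
Let $\Phi(x)=x+\chi(x)\in\R^d$ be the harmonic embedding of $\C$. Thus $H\Phi=0$ on $\C$, the corrector $\chi$ is sublinear, and its increments are stationary. By~\cite[Theorem 1]{D}, for every $p<\infty$,
\begin{equation}\label{e.corr}
\|\rho(x)\rho(y)(\chi(x)-\chi(y))\|_p\le C_p\log^{1/2}(2+|x-y|).
\end{equation}
We normalize $\chi$ to vanish at a point of $\C$ closest to the origin. The distance to this point has moments of all orders, so $\|\rho(x)\chi(x)\|_2\le C\log(2+|x|)$. The annealed invariance principle~\cite{DFGW} provides $D>0$ such that, for $k\in\R^d$ and $s>0$,
\begin{equation}\label{e.IP}
\lim_{L\to\infty}\int e^{-sL^2\mu}\,\nu_{k/L}(d\mu)=e^{-sD|k|^2},
\qquad
\sum_{l=1}^d\E\big[\rho(0)\a(b_l)\nabla\Phi(b_l)\otimes\nabla\Phi(b_l)\big]=\theta D\,\mathrm{Id}.
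\end{equation}

\subsection{Concentration inequalities}
Let $\a^e$ be the environment in which $\a(e)$ is replaced by an independent copy, and write $X^e:=X(\a^e)$. Order the bonds $\{x,x+\mathfrak e_l\}$ lexicographically in $(x,l)$. Let $\F_e$ be generated by the variables $\a(e')$ with $e'\le e$. The martingale increments of $X$ are $\E[X-X^e|\F_e]$. Their orthogonality and Burkholder's inequality give, for $p\ge2$,
\begin{gather}
\cov(X,X')=\sum_e\E\Big[\E[X-X^e|\F_e]\;\E[X'-X'^e|\F_e]\Big],\label{e.cov}\\
\|X-\E X\|_p^2\le C_p\sum_e\|X-X^e\|_p^2 .\label{e.ES}
\end{gather}
Both are proved for functions of finitely many variables and extended by approximation. The inequality~\eqref{e.ES} holds for any countable independent family.

We also need the matrix Hoeffding inequality~\cite[Theorem 1.3]{Tr}. If $X_j$ are independent, centered, self-adjoint $n\times n$ matrices and $X_j^2\le A_j$ with $A_j$ deterministic, then
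\begin{equation}\label{e.tropp}
\P\Big[\Big\|\sum_jX_j\Big\|\ge t\Big]\le2n\exp\Big(-\frac{t^2}{8\|\sum_jA_j\|}\Big).
\end{equation}

\subsection{The scattering constant}
Resampling a bond can change the stiffness of the cluster or its mass. We record the two effects by
\[
A(e):=(\a(e)-\a^e(e))\,\nabla\Phi(e)\otimes\nabla\Phi^e(e)\,\indc_{\{e\subseteq\C\cap\C^e\}},
\qquad
M(e):=\sum_{y\in\Zd}(\rho(y)-\rho^e(y)).
\]
Here $e\subseteq\C$ means that both endpoints of $e$ belong to $\C$. The pair $\Xi(e):=(A(e),M(e))$ takes values in $\R^{d\times d}\times\R$ and has moments of all orders, by~\eqref{e.corr} and Proposition~\ref{p.geom}. Define the bilinear form
\[
\Q(Z,Z'):=\sum_{l=1}^d\E\Big[\E[Z\cdot\Xi(b_l)|\F_{b_l}]\;\E[Z'\cdot\Xi(b_l)|\F_{b_l}]\Big],
\]
write $\Q[Z]:=\Q(Z,Z)$, and set, with the Frobenius norm on matrices,
\begin{equation}\label{e.gamma}
\gamma:=\frac{\pi|\mathbb S^{d-1}|}{4(2\pi)^d\theta^2D^{3/2}}\sum_{l=1}^d\E\Big[\frac1{d^2}\big|\E[A(b_l)|\F_{b_l}]\big|^2+D^2\,\E[M(b_l)|\F_{b_l}]^2\Big].
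\end{equation}
When $\mathfrak p=1$ the mass term vanishes, and $\Q$ is the covariance familiar from the fluctuation theory of homogenization~\cite{BSW,DGO}.

\begin{lemma}\label{l.pos}
The matrix $A(e)$ is symmetric, and $\gamma>0$.
\end{lemma}

\begin{proof}
Suppose that $e\subseteq\C\cap\C^e$. Then the two clusters coincide, and $\Phi-\Phi^e$ is, up to a constant, a multiple of the finite-energy dipole at $e$; see~\cite[Section 3.2, Case 3]{D}. Evaluating at $e$ gives
\[
\nabla\Phi(e)=\big(1-(\a(e)-\a^e(e))\,r(e)\big)\nabla\Phi^e(e),
\]
where $r(e)>0$ is the effective resistance between the endpoints of $e$ in $\a$. We have $\a(e)r(e)\le1$. The inequality is strict if $\a^e(e)=0$, since another open path then joins the endpoints. Hence the scalar factor above is positive, and $A(e)$ is symmetric.

Exchanging $\a$ and $\a^e$ preserves their joint law, so
\[
\E[\a(e)\tr A(e)]=\tfrac12\E\big[(\a(e)-\a^e(e))^2\,\nabla\Phi(e)\cdot\nabla\Phi^e(e)\,\indc_{\{e\subseteq\C\cap\C^e\}}\big],
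\]
and the integrand on the right is nonnegative. By~\eqref{e.IP}, for some $e=b_l$, with positive probability $e$ is an open bond of $\C$ with $\nabla\Phi(e)\ne0$. Closing such a bond cannot detach a finite set, because the flux of a harmonic function out of a finite set vanishes. So $e\subseteq\C^e$ on this event. Moreover $\a^e(e)\ne\a(e)$ with positive conditional probability. Thus $\E[\a(e)\tr A(e)]>0$, and $\E[A(e)|\F_e]$ is not identically zero.
\end{proof}

\subsection{Scattering by weak disorder}
The next proposition is proved in Appendix~\ref{s.app}.

\begin{proposition}\label{p.weak}
There is $\beta=\beta(d)\in(0,\frac1{2(d+1)})$ with the following property. Let $\delta\to0$ along a sequence and set $\ell:=\lceil\delta^{-\beta}\rceil$. Let $h_\delta$ and $W=W_\delta$ be real symmetric operators on $\ell^2(\Zd)$, of range at most $\ell$, which satisfy the conditions below.
\begin{enumerate}
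\item[(a)] The operator $h_\delta$ is a deterministic convolution. Its symbol converges in $C^\infty$ of the torus to a function $h$ which vanishes exactly on a sphere $\{|q|=\kappa\}$, $0<\kappa<\pi$, and has nonzero gradient there.
\item[(b)] The operator $W$ is stationary and centered, and $|W(x,y)|\le\delta\ell$. For some i.i.d.\ family $(\mathbf b_z)_{z\in\Zd}$, the entry $W(x,y)$ is a function of $(\mathbf b_z)_{|z-x|\le3\ell}$.
\item[(c)] The quantity $\delta^{-2}\E[W(0,x)W(y,z)]$ converges to a limit $\Gamma(x,y,z)$. For every $m$, its absolute value is at most $C_m(1+|x|+|y|+|z|)^{-m}$.
\end{enumerate}
Let $k_\delta\to k$ with $h_\delta(k_\delta)=o(\delta^2)$. Fix $w$ with $\Im w>0$ and put $R:=(h_\delta+W-\delta^2w)^{-1}$. Then
\[
\delta^2\hat R(k_\delta)\longrightarrow-\frac1{w+\Theta},
\]
where
\begin{equation}\label{e.Theta}
\Theta:=\lim_{\eta\downarrow0}\int_{[-\pi,\pi]^d}\frac{\Gamma_k(q)}{h(q)-i\eta}\frac{dq}{(2\pi)^d},
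\qquad
\Gamma_k(q):=\sum_{x,y,z}\Gamma(x,y,z)e^{iq\cdot(x-y)+ik\cdot z}.
\end{equation}
\end{proposition}

\section{The coarse-grained operator}\label{s.coarse}

\subsection{Construction and locality}
Fix a radial Schwartz function $\varphi\ge0$ which is positive on $[0,1]^d$ and whose Fourier transform is supported in $\{|k|<\pi\}$. Let $L$ be a large integer. For a function $F$ on $\R^d$ and $v\in\Zd$, write
\[
F^v:=F(\cdot-v),\qquad F_L(x):=L^{-d/2}F(x/L),\qquad\cu_v:=(Lv+[0,L)^d)\cap\Zd .
\]
The spatial averages of $u$ are $Qu(v):=\la\varphi^v_L,u\ra$. By Poisson summation, $Q^*Q$ has kernel $L^{-d}(\varphi*\varphi)((x-y)/L)$ and symbol $\hat\varphi(L\xi)^2$. For the same reason, if $k\in[-\pi,\pi]^d$,
\begin{equation}\label{e.poisson}
Q^*\pw_k=L^{-d/2}\hat\varphi(k)\pw_{k/L},\qquad Q\pw_{k/L}=L^{d/2}\hat\varphi(k)\pw_k .
\end{equation}

Let $\rt(x)$ be the indicator that the open cluster of $x$ has diameter at least $L$. Like $\rho$, it commutes with $H$. Given a constant $N\ge2$, call the block $\cu_v$ \emph{good} if $\sum_{\cu_v}\rt\ge cL^d$ and, for all $u$,
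\[
\sum_{x,y\in B_{NL}(Lv)}\rt(x)\rt(y)|u(x)-u(y)|^2\le C(NL)^{d+2}\sum_{e\subseteq B_{CNL}(Lv)}\a(e)|\nabla u(e)|^2,
\]
with the constants of Proposition~\ref{p.geom}. Let $V(x):=0$ if $\rt(x)=1$ and $x$ lies in a good block, and $V(x):=1$ otherwise. The variables $\rt(x)$ and $V(x)$ depend only on the bonds within distance $C_0L$ of $x$, for some $C_0=C_0(N)$. By Proposition~\ref{p.geom},
\begin{equation}\label{e.rare}
\sup_x\P\big[\rt(x)\ne\rho(x)\text{ or }V(x)\rho(x)\ne0\big]\quad\text{is negligible.}
\end{equation}
We introduce the penalized operator
\[
T:=L^2H+V+\rt\,Q^*Q\,\rt .
\]

\begin{lemma}\label{l.coercive}
If $N$ is large enough, there is $c_0>0$ such that $T\ge c_0$ for all $L$ and all environments.
\end{lemma}

\begin{proof}
The operator $T$ commutes with $\rt$ and is at least $1$ on the functions supported in $\{\rt=0\}$. So let $u=\rt u$. For a good block $\cu_v$, let $m_v$ be the mean of $u$ over $\cu_v\cap\{\rt=1\}$, and set $B:=B_{NL}(Lv)$. Jensen's inequality gives
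\[
\|\rt(u-m_v)\|_{\ell^2(B)}\le C_NI_v,\qquad I_v:=L\|\sqrt\a\,\nabla u\|_{\ell^2(B_{CNL}(Lv))}.
\]
Split $u=m_v\rt\indc_B+(u-m_v)\rt\indc_B+u\indc_{B^c}$ in the definition of $Qu(v)$. Since $\la\varphi_L^v,\rt\indc_B\ra\ge cL^{d/2}$, this bounds $L^{d/2}|m_v|$, and we obtain
\[
\|u\|_{\ell^2(\cu_v)}\le C|Qu(v)|+C_NI_v+C\sum_{|v'-v|\ge N-1}|v'-v|^{-d-1}\|u\|_{\ell^2(\cu_{v'})},
\]
with $C$ independent of $N$. On the other blocks $u=Vu$. By Young's inequality,
\[
\|u\|\le C_N\la u,Tu\ra^{1/2}+CN^{-1}\|u\|,
\]
and the last term is absorbed for large $N$.
\end{proof}

We fix such an $N$. We then fix $\kappa>0$ so small that $E_0:=D\kappa^2$ satisfies
\[
4E_0\le c_0\qquad\text{and}\qquad4E_0\le D|k|^2+\theta\hat\varphi(k)^2\quad\text{for all }k\in\R^d.
\]
In particular $\hat\varphi\ne0$ on $\{|k|=\kappa\}$, so $\kappa<\pi$. For complex $\zeta$ with $|\zeta|\le2E_0$, we have
\begin{equation}\label{e.coercive}
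T-\Re\zeta\ge\tfrac12T\ge c(1+L^2H).
\end{equation}
The \emph{coarse-grained operator} is
\[
S(\zeta):=Q\rt\,(T-\zeta)^{-1}\rt\,Q^*.
\]
It is stationary on the lattice of blocks, and it is real and symmetric for real $\zeta$. Its first two derivatives in $\zeta$ are bounded in operator norm by a deterministic constant. When $\Im\zeta>0$, the resolvent identity removes the penalization:
\begin{equation}\label{e.undo}
\mathcal R(\zeta)(1-S(\zeta))=1,\qquad\text{where}\quad\mathcal R(\zeta):=1+Q\rt\,(L^2H+V-\zeta)^{-1}\rt\,Q^*.
\end{equation}
To study the entries of $S=S(\zeta)$, set $u_v:=(T-\zeta)^{-1}\rt\varphi_L^v$ and $g_v:=\varphi^v_L-Q^*Qu_v$. Then
\begin{equation}\label{e.cell}
u_v=\rt u_v,\qquad(L^2H+V-\zeta)u_v=\rt g_v,\qquad S(v',v)=\la\varphi_L^{v'},u_v\ra .
\end{equation}

\begin{lemma}[Locality]\label{l.local}
For every $m$, every environment and $|\zeta|\le2E_0$,
\begin{gather}
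\|\la\cdot/L-v\ra^mu_v\|+L\|\la\cdot/L-v\ra^m\sqrt\a\,\nabla u_v\|\le C_m,\label{e.decay}\\
|S(v',v)|\le C_m\la v-v'\ra^{-m},\qquad|g_v(x)|\le C_mL^{-d/2}\la x/L-v\ra^{-m}.\label{e.decay2}
\end{gather}
If two environments agree in $B_{tL}(Lv)$, with $t\ge1$, then their values of $S(v',v)$ differ by at most $C_mL^2t^{-m}$.
\end{lemma}

\begin{proof}
Use the bounded weight $\vartheta(x):=(K+\min(|x/L-v|,n))^m$. For $x\sim y$,
\[
\Re\big[(\vartheta_x^2\bar u_x-\vartheta_y^2\bar u_y)(u_x-u_y)\big]=|\vartheta_xu_x-\vartheta_yu_y|^2-(\vartheta_x-\vartheta_y)^2\Re(u_x\bar u_y),
\]
and $(\vartheta_x-\vartheta_y)^2\le C_m(KL)^{-2}\vartheta_x\vartheta_y$. Schur's test gives $\|\vartheta Q^*Q\vartheta^{-1}-Q^*Q\|\le C_m/K$. Therefore
\[
\Re\la\vartheta^2u,(T-\zeta)u\ra\ge\la\vartheta u,(T-\Re\zeta)\vartheta u\ra-C_mK^{-1}\|\vartheta u\|^2 .
\]
Take $u=u_v$, choose $K$ large, use~\eqref{e.coercive} and let $n\to\infty$. This proves~\eqref{e.decay}, and~\eqref{e.decay2} follows by the Cauchy--Schwarz inequality.

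For the last claim we may assume $t\ge4C_0$. The coefficients $\a,V,\rt$ of the two environments then agree in $B_{tL/2}(Lv)$. Outside $B_{tL/4}(Lv)$, the functions $u_v$, $Q^*Qu_v$ and $\varphi_L^v$ have norm at most $C_mt^{-m}$. So the function $u_v$ of the first environment solves the equation of the second up to an error of norm $C_mL^2t^{-m}$. We conclude by~\eqref{e.coercive}.
\end{proof}

\subsection{Two-scale expansion}\label{ss.two}
In this subsection and in Section~\ref{s.fluct}, the parameter $\zeta=E\in[0,2E_0]$ is real. It may depend on $L$, and it converges to some $E_*$ as $L\to\infty$. All bounds are uniform in $E$. Define real radial Schwartz functions $U$ and $G$ by
\[
\hat U(k):=\frac{\hat\varphi(k)}{D|k|^2+\theta\hat\varphi(k)^2-E_*},\qquad G:=\varphi-\theta\,\varphi*\varphi*U=(-D\Delta-E_*)U .
\]
For a random field $F$ on the sites, set
\[
\|F\|_{p,v}:=\Big(L^{-d}\sum_{x\in\cu_v}\E|F(x)|^p\Big)^{1/p}.
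\]
For a field on the bonds we sum over $x_e\in\cu_v$. A sequence of fields indexed by $L$ is \emph{localized} if $\|F\|_{p,v}\le C_{p,m}\la v\ra^{-m}$ for all $p,m,v$. We write $F\approx F'$ if $\|F-F'\|_{p,v}\to0$ for all $p$ and $v$.

If the variables $Y(x)$ have uniformly bounded moments of every order, H\"older's inequality gives
\begin{equation}\label{e.spread}
\Big\|\sum_{|z|\le Y(\cdot)}|F(\cdot+z)|\Big\|_{p,v}\le C_{p,m}\sum_{z\in\Zd}\la z\ra^{-m}\|F(\cdot+z)\|_{2p,v}.
\end{equation}
Summation over such a random neighborhood therefore preserves localization. For localized fields, it also preserves the relation $F\approx0$.

\begin{lemma}\label{l.two}
The fields on both sides of the following relations are localized, and
\begin{gather*}
L^{d/2}\rho u_0\approx\rho\,U(\cdot/L),\qquad L^{d/2}g_0\approx G(\cdot/L),\\
L^{d/2+1}\nabla u_0(e)\indc_{\{e\subseteq\C\}}\approx\nabla U(x_e/L)\cdot\nabla\Phi(e)\indc_{\{e\subseteq\C\}} .
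\end{gather*}
Moreover, the symbol of $1-\E[S(E)]$ converges in $C^\infty$ of the torus to
\begin{equation}\label{e.h}
h^{E_*}(k):=\frac{D|k|^2-E_*}{D|k|^2+\theta\hat\varphi(k)^2-E_*}.
\end{equation}
\end{lemma}

\begin{proof}
We first bound all moments, then prove convergence in mean square, and finally interpolate.

\smallskip
\emph{Step 1. Moment bounds.} By~\eqref{e.cell} and Duhamel's formula, $u:=\rho u_0$ satisfies
\[
u=e^Ep_{L^2}u+\int_0^1e^{sE}p_{sL^2}(\rho g_0-Vu)\,ds .
\]
We have $\|u\|\le C$ and $|g_0|\le CL^{-d/2}$. So~\eqref{e.heat} gives, for $x\in\C$ and each open bond $e\ni x$,
\[
|u(x)|+L|\nabla u(e)|\le CY(x)L^{-d/2}+CL\sum_{x'\in e}\int_0^1\sum_yp_{sL^2}(x',y)V(y)\rho(y)\,ds .
\]
Each moment of the last term is negligible, by~\eqref{e.davies} and~\eqref{e.rare}. Hence $L^{d/2}\rho u_0$, $L^{d/2}g_0$, and $L^{d/2+1}\nabla u_0$ on the open bonds of $\C$, have bounded moments of every order.

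\smallskip
\emph{Step 2. Convergence in mean square.} Let $F:=(1-D\Delta)U$ and $u_*:=(1+L^2H)^{-1}\rho F_L$. By~\eqref{e.mult} and~\eqref{e.IP},
\[
\E\|u_*-\rho U_L\|^2=\theta\int|\hat U(k)|^2\int\Big|\frac{1+D|k|^2}{1+L^2\mu}-1\Big|^2\nu_{k/L}(d\mu)\frac{dk}{(2\pi)^d}\longrightarrow0 .
\]
Let $\tilde u:=\rho\,(U_L+L^{-1}\chi\cdot(\nabla U)_L)$. By the bound on $\chi$ and Taylor's formula, the two fields
\[
\tilde u-\rho U_L\qquad\text{and}\qquad L\nabla\tilde u(e)-(\nabla U)_L(x_e)\cdot\nabla\Phi(e)
\]
tend to zero in $L^2(\P;\ell^2)$, the second being restricted to the open bonds of $\C$. Write $\mathcal E(u):=\la u,(1+L^2H)u\ra$. The second identity in~\eqref{e.IP} yields
\[
\E[\mathcal E(\tilde u)]\to\theta\int(U^2+D|\nabla U|^2)=\theta\int FU .
\]
Both $\E\la F_L,u_*\ra$ and $\E\la F_L,\tilde u\ra$ have this limit too. Consequently
\[
\E[\mathcal E(u_*-\tilde u)]=\E\la F_L,u_*\ra-2\E\la F_L,\tilde u\ra+\E[\mathcal E(\tilde u)]\longrightarrow0 .
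\]
It remains to compare $u_*$ with $u_0$. We compute
\[
(T-E)(u_*-u_0)=\rho F_L-(1+E)u_*+Vu_*+\rt\,Q^*Qu_*-\rt\varphi_L .
\]
The ergodic theorem gives $\E\|Q(\rho-\theta)U_L\|^2\to0$. Together with~\eqref{e.rare}, this shows that the right-hand side equals
\[
\rho\,\big(F-(1+E_*)U+\theta\,\varphi*\varphi*U-\varphi\big)_L=0
\]
up to an error tending to zero in $L^2(\P;\ell^2)$. By~\eqref{e.coercive}, $\E[\mathcal E(u_0-u_*)]\to0$. It follows also that $\E\|g_0-G_L\|^2\to0$.

\smallskip
\emph{Step 3. Conclusion.} For $p=2$, Lemma~\ref{l.local} gives the decay and Step 2 gives the convergence, on the sites and on the open bonds. Interpolation with Step 1 extends both to every $p$. For a closed bond $e\subseteq\C$, we sum the gradients along the open path of Proposition~\ref{p.geom} and use~\eqref{e.spread}. Along this path $\nabla U(\cdot/L)$ varies by at most $CY(x_e)/L$, and the increments of $\Phi$ add up to $\nabla\Phi(e)$. This proves the three relations.

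Finally, Step 2 gives $\E[S(v,0)]\to\theta\int\varphi^vU$. By~\eqref{e.decay2} and Poisson summation, the symbol of $\E[S]$ converges in $C^\infty$ to $\theta\hat\varphi\hat U=1-h^{E_*}$.
\end{proof}

\section{Estimates of the fluctuations of the spatial averages}\label{s.fluct}

We now show that the entries of $S=S(E)$ fluctuate on the scale $L^{-d/2}$, and we identify their covariance. For $v,v'\in\Zd$, define a function with values in $\R^{d\times d}\times\R$ by
\[
Z_{v,v'}:=\big(-\nabla U^v\otimes\nabla U^{v'},\;E_*U^vU^{v'}+U^vG^{v'}+G^vU^{v'}\big).
\]

\begin{proposition}\label{p.fluct}
For all $p$ and $m$,
\begin{gather}
\|S(v,v')-\E[S(v,v')]\|_p\le C_pL^{-d/2},\label{e.conc}\\
L^d\big|\cov\big(S(0,x),S(y,z)\big)\big|\le C_m(1+|x|+|y|+|z|)^{-m},\label{e.covbound}\\
\lim_{L\to\infty}L^d\cov\big(S(0,x),S(y,z)\big)=\int_{\R^d}\Q\big(Z_{0,x}(s),Z_{y,z}(s)\big)\,ds .\label{e.covlim}
\end{gather}
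\end{proposition}

The proposition follows from a description of the effect of one bond.

\begin{lemma}[Resampling one bond]\label{l.resample}
The field $F_{v,v'}(e):=L^d(S-S^e)(v,v')$ satisfies
\[
\|F_{v,v'}\|_{p,v''}\le C_{p,m}\la v-v''\ra^{-m}\la v'-v''\ra^{-m}
\qquad\text{and}\qquad
F_{v,v'}(e)\approx Z_{v,v'}(x_e/L)\cdot\Xi(e).
\]
\end{lemma}

\begin{proof}
Write $u:=u_v$, $g:=g_v$, $u':=u_{v'}^e$ and $g':=g_{v'}^e$. Since $S$ and $S^e$ are symmetric,
\begin{equation}\label{e.diff}
(S-S^e)(v,v')=\la\varphi_L^{v'},u\ra-\la u',\varphi_L^v\ra=\la g',u\ra-\la u',g\ra .
\end{equation}
Let $\Omega_e$ be the event that $\rt=\rho$ and $V\rho=0$ throughout $B_{2C_0L}(x_e)$, in both environments. Its complement has negligible probability. By the last claim of Lemma~\ref{l.local}, used around $v$ and around $v'$,
\[
|(S-S^e)(v,v')|\le C_mL^2\la x_e/L-v\ra^{-m}\la x_e/L-v'\ra^{-m}.
\]
The complement of $\Omega_e$ can therefore be discarded in both assertions.

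On $\Omega_e$, a finite cluster touching $e$ has diameter less than $L$. Hence $\rt-\rt^e=\rho-\rho^e$ everywhere. Moreover $V=V^e$ on the set $\{\rt=\rt^e=1\}$. We distinguish three cases.

\smallskip
\textbf{Case 1.} $\C=\C^e$. Inserting the equations~\eqref{e.cell} for $u$ and $u'$ into~\eqref{e.diff} gives
\begin{equation}\label{e.case1}
(S-S^e)(v,v')=L^2\la u',(H^e-H)u\ra=-L^2(\a(e)-\a^e(e))\nabla u(e)\nabla u'(e).
\end{equation}
This vanishes unless $e\subseteq\C$. Indeed, if $\a(e)\ne\a^e(e)$ then $e$ is open in one of the environments, so either both endpoints belong to $\C$ or neither does. In the second situation $u$ vanishes at both.

\smallskip
\textbf{Case 2.} $\C\supsetneq\C^e$. Then $\mathcal K:=\C\setminus\C^e$ is a finite cluster of $\a^e$, attached in $\a$ by the bond $e$ to a point $\bar x\in\C^e$. Test the equation for $u$ with $u'+u'(\bar x)\indc_{\mathcal K}$. This function has zero gradient on $e$ and inside $\mathcal K$, and $V=0$ on $\mathcal K$. We obtain
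\[
\la(L^2H^e+V^e-E)u',u\ra-Eu'(\bar x)\sum_{\mathcal K}u=\la u',g\ra+u'(\bar x)\sum_{\mathcal K}g .
\]
The first term equals $\la\rt^eg',u\ra=\la g',u\ra-\sum_{\mathcal K}g'u$. So, by~\eqref{e.diff},
\begin{equation}\label{e.case2}
(S-S^e)(v,v')=\sum_{y\in\mathcal K}\big(Eu(y)u'(\bar x)+u(y)g'(y)+g(y)u'(\bar x)\big).
\end{equation}
Here $|\mathcal K|=M(e)\le Y^e(x_e)$.

\smallskip
\textbf{Case 3.} $\C\subsetneq\C^e$. Exchanging the two environments gives the analogue of~\eqref{e.case2} with the opposite sign, and $M(e)=-|\C^e\setminus\C|$.

\smallskip
We now apply Lemma~\ref{l.two}, translated to $v$ or to $v'$, to each factor in~\eqref{e.case1} and~\eqref{e.case2}. This is legitimate for $u'$ and $g'$ because $\a^e$ has the law of $\a$ for each fixed $e$, and the norms involve one bond at a time. We use~\eqref{e.spread} for the sums over $\mathcal K$, on which $U^v(\cdot/L)$ and $G^v(\cdot/L)$ vary by at most $C|\mathcal K|/L$. H\"older's inequality then gives both assertions. Case~1 produces the component $A(e)$ of $\Xi(e)$, and Cases~2 and~3 produce the component $M(e)$.
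\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.fluct}]
By~\eqref{e.ES} and Jensen's inequality in each block, for $p\ge2$,
\[
\|S(v,v')-\E[S(v,v')]\|_p^2\le C_pL^{-d}\sum_{v''}\|F_{v,v'}\|_{p,v''}^2\le C_pL^{-d}.
\]
By~\eqref{e.cov},
\[
L^d\cov\big(S(0,x),S(y,z)\big)=L^{-d}\sum_e\E\Big[\E[F_{0,x}(e)|\F_e]\;\E[F_{y,z}(e)|\F_e]\Big].
\]
The block $\cu_v$ contributes at most $\|F_{0,x}\|_{2,v}\|F_{y,z}\|_{2,v}$ in absolute value, which proves~\eqref{e.covbound}. Conditional expectation is a contraction and the field $\E[\Xi(e)|\F_e]$ is stationary. By Lemma~\ref{l.resample}, the contribution of $\cu_v$ therefore differs by $o(1)$ from a Riemann sum for $\int_{v+[0,1)^d}\Q(Z_{0,x},Z_{y,z})$. Dominated convergence in $v$ gives~\eqref{e.covlim}.
\end{proof}

\section{Rayleigh's law and the time horizon of homogenization}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.line}]
It suffices to consider a sequence $\xi\to0$ along which $\xi/|\xi|$ converges to a unit vector $n$. Set
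\[
L:=\lfloor\kappa/|\xi|\rfloor,\qquad k_\delta:=L\xi\longrightarrow k:=\kappa n,\qquad\delta:=L^{-d/2},\qquad\sigma:=\frac1{\theta\hat\varphi(k)^2},
\]
and let $\ell$ be as in Proposition~\ref{p.weak}. The proof has four steps.
\begin{itemize}
\item Step 1 brings $1-S(E)$ into the form required by Proposition~\ref{p.weak}.
\item Step 2 treats the dependence of $S$ on the spectral parameter.
\item Step 3 deduces a Cauchy limit for $\nu_\xi$.
\item Step 4 computes its width.
\end{itemize}

\smallskip
\emph{Step 1.} The function $E\mapsto1-\hat{S(E)}(k_\delta)$ is real and continuous. By Lemma~\ref{l.two}, it converges uniformly on $[0,2E_0]$ to $h^E(k)$, which vanishes only at $E_0$ and changes sign there. So there are $E_L\to E_0$ with $\hat{S(E_L)}(k_\delta)=1$. Let $h_\delta$ be obtained from $1-\E[S(E_L)]$ by deleting the entries at distance larger than $\ell$. Since $\ell$ grows like a power of $L$, the deleted part is negligible by~\eqref{e.decay2}. Thus (a) holds with $h:=h^{E_0}$, and $h_\delta(k_\delta)=o(\delta^2)$.

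Let $\mathbf b_z$ be the family of conductances $\a(e)$ with $x_e\in\cu_z$, and let $S^\circ:=S(E_L)-\E[S(E_L)]$. Define
\[
X(v,v'):=\indc_{\{|v-v'|\le\ell\}}\,\E\Big[S^\circ(v,v')\indc_{\{|S^\circ(v,v')|\le\delta\ell/2\}}\,\Big|\,\mathbf b_z,\ z\in B_{2\ell}(v)\cup B_{2\ell}(v')\Big]
\]
and $W:=\E[X]-X$. Condition (b) holds by construction. The truncation in size has a negligible effect, by~\eqref{e.conc} with $p$ large. The conditioning and the truncation in range have a negligible effect, by Lemma~\ref{l.local}. Therefore
\begin{equation}\label{e.decomp}
1-S(E_L)=h_\delta+W+\mathcal N,\qquad\text{where }\sum_v\|\mathcal N(0,v)\|_2\text{ is negligible.}
\end{equation}
The covariance $\E[W(0,x)W(y,z)]$ vanishes unless $x,y,z\in B_{C\ell}$, and it differs negligibly from that of $S$. So (c) follows from Proposition~\ref{p.fluct}, and $\Gamma$ is the right-hand side of~\eqref{e.covlim} with $E_*=E_0$.

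\smallskip
\emph{Step 2.} Fix $w$ with $\Im w>0$, and set
\[
\zeta:=E_L+\delta^2w,\qquad\psi:=(h_\delta+W-\sigma\delta^2w)^{-1}\pw_{k_\delta}.
\]
We claim that
\begin{equation}\label{e.approx}
\|(1-S(\zeta))\psi-\pw_{k_\delta}\|_*\longrightarrow0 .
\end{equation}
By~\eqref{e.bloch} and~\eqref{e.CT}, $\|\psi\|_*\le C\delta^{-2}$ and $\sup|\psi|\le\delta^{-C}$. The second bound shows that $\|\mathcal N\psi\|_*$ is negligible. By~\eqref{e.decomp} and Taylor's formula, it is then enough to prove
\begin{equation}\label{e.deriv}
\|(S'(E_L)-\sigma)\psi\|_*=o(\delta^{-2}).
\end{equation}

Since $\|W\|\le C\delta\ell^{d+1}\to0$, the equation for $\psi$ gives $\|h_\delta\psi\|_*=o(\delta^{-2})$, and hence $\|h\psi\|_*=o(\delta^{-2})$. The truncation of Step 1 can be performed at any real $E\in[0,2E_0]$, and it gives in the same way
\[
\|(S(E)-\E[S(E)])\psi\|_*=o(\delta^{-2}).
\]
Fix a small $t>0$. The operator $S'(E_L)$ is within $Ct$ of $t^{-1}(S(E_L+t)-S(E_L))$. By Lemma~\ref{l.two}, the symbol of the expectation of this quotient is uniformly within $Ct+o(1)$ of
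\[
j(q):=-\partial_Eh^E(q)\big|_{E=E_0}=\frac{\theta\hat\varphi(q)^2}{(D|q|^2+\theta\hat\varphi(q)^2-E_0)^2}.
\]
The function $j$ equals $\sigma$ on the sphere $\{h=0\}$, so $j-\sigma$ is the product of $h$ and a smooth function. Thus $\|(j-\sigma)\psi\|_*=o(\delta^{-2})$. Altogether $\limsup\delta^2\|(S'(E_L)-\sigma)\psi\|_*\le Ct$. Letting $t\to0$ proves~\eqref{e.deriv}, and with it~\eqref{e.approx}.

\smallskip
\emph{Step 3.} The operator $\mathcal R(\zeta)$ of~\eqref{e.undo} has norm at most $C\delta^{-2}$. Applying it to~\eqref{e.approx} gives $\|\psi-\mathcal R(\zeta)\pw_{k_\delta}\|_*=o(\delta^{-2})$. By Proposition~\ref{p.weak},
\[
\delta^2\hat{\mathcal R(\zeta)}(k_\delta)\longrightarrow-\frac1{\sigma w+\Theta}.
\]
We next remove $V$ and $\rt$. With $R_0:=(L^2H-\zeta)^{-1}$ and $R_V:=(L^2H+V-\zeta)^{-1}$, we have
\[
\rt R_V\rt-\rho R_0=R_V(\rt-\rho)-R_VV\rho R_0 .
\]
By~\eqref{e.CT} and~\eqref{e.rare}, the expected absolute row sums of this operator are negligible. Using~\eqref{e.mult} and~\eqref{e.poisson}, we find
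\[
\hat{\mathcal R(\zeta)}(k_\delta)=1+\theta\hat\varphi(k_\delta)^2\int\frac{\nu_\xi(d\mu)}{L^2\mu-\zeta}+o(1).
\]
It follows that, for every $w$ in the upper half-plane,
\[
\int\frac{\nu_\xi(d\mu)}{L^d(L^2\mu-E_L)-w}\longrightarrow-\frac1{w+\Theta/\sigma}.
\]
The limit is the Stieltjes transform of the Cauchy law with center $-\Re\Theta/\sigma$ and half-width $\Im\Theta/\sigma$, understood as a point mass if the width is zero. Hence $L^d(L^2\Lambda_\xi-E_L)$ converges to this law. In particular $L\sqrt{\Lambda_\xi}+\sqrt{E_L}\to2\kappa\sqrt D$ in probability. Dividing by this factor and using $L|\xi|\to\kappa$, we see that
\begin{equation}\label{e.cauchy}
\frac{\sqrt{\Lambda_\xi}-\sqrt{E_L}/L}{|\xi|^{d+1}}\quad\text{converges to a Cauchy law of half-width}\quad\gamma(n):=\frac{\Im\Theta}{2\sigma\sqrt D\,\kappa^{d+2}}.
\end{equation}

\smallskip
\emph{Step 4.} For $q\in[-\pi,\pi]^d$, Poisson summation gives $\sum_ve^{iq\cdot v}U^v(s)=\hat U(q)e^{iq\cdot s}$, and similarly for $G$. Define the real vector
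\[
Z(q):=\Big(-\hat U(k)\hat U(q)\,k\otimes q,\;E_0\hat U(k)\hat U(q)+\hat U(k)\hat G(q)+\hat G(k)\hat U(q)\Big).
\]
By Lemma~\ref{l.pos}, $\Q$ is unchanged when a matrix component is transposed. Up to such a transposition,
\[
\sum_{y,z}e^{-iq\cdot y+ik\cdot z}Z_{y,z}(s)=e^{i(k-q)\cdot s}Z(q),
\qquad
\int_{\R^d}\sum_xe^{iq\cdot x}Z_{0,x}(s)\,e^{i(k-q)\cdot s}\,ds=Z(q).
\]
Therefore $\Gamma_k(q)=\Q[Z(q)]$, which is real. On the sphere $\{|q|=\kappa\}$ we have $\hat G=0$, $\hat U^2=\sigma/\theta$ and $|\nabla h|=2\sigma D\kappa$. So $Z(\kappa n')=-\kappa^2\sigma\theta^{-1}(n\otimes n',-D)$ for each unit vector $n'$. The Sokhotski--Plemelj formula applied to~\eqref{e.Theta} gives
\[
\Im\Theta=\frac\pi{(2\pi)^d}\,\frac{\kappa^{d-1}}{2\sigma D\kappa}\,\frac{\kappa^4\sigma^2}{\theta^2}\int_{\mathbb S^{d-1}}\Q[(n\otimes n',-D)]\,dn',
\]
that is,
\[
\gamma(n)=\frac\pi{4(2\pi)^d\theta^2D^{3/2}}\int_{\mathbb S^{d-1}}\Q[(n\otimes n',-D)]\,dn'.
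\]
The cross term between stiffness and mass is odd in $n'$ and integrates to zero. Hence $\gamma(n)$ is the restriction of a quadratic form to the unit sphere. The measure $\nu_\xi$ is unchanged by permutations and sign changes of the coordinates of $\xi$. By~\eqref{e.cauchy}, the same is true of $\gamma(n)$. A quadratic form with these symmetries is a multiple of $|n|^2$, so $\gamma(n)$ is constant.

The average of $(n\cdot An')^2$ over $n,n'\in\mathbb S^{d-1}$ is $|A|^2/d^2$. So the constant is the number $\gamma$ of~\eqref{e.gamma}, which is positive by Lemma~\ref{l.pos}. A Cauchy law has a unique median, so the medians converge in~\eqref{e.cauchy} and we may center at $\omega(\xi)$. Finally $L\omega(\xi)\to\sqrt{E_0}=\kappa\sqrt D$, which gives $\omega(\xi)/|\xi|\to\sqrt D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.time}]
For small $\ep$ we have $\hat f_\ep(\xi)=\ep^{-d/2}\hat f(\xi/\ep)$ on $[-\pi,\pi]^d$. By~\eqref{e.mult}, the function $m_\ep:=\theta^{-1}\E[u_\ep(t_\ep)]$ has Fourier transform $\hat f_\ep(\xi)\int e^{-it_\ep\sqrt\mu}\,\nu_\xi(d\mu)$. Convergence in law implies locally uniform convergence of characteristic functions. So Theorem~\ref{t.line} gives, for each $k\ne0$,
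\[
e^{it_\ep\omega(\ep k)}\int e^{-it_\ep\sqrt\mu}\,\nu_{\ep k}(d\mu)\longrightarrow e^{-\gamma\tau|k|^{d+1}}.
\]
By Plancherel's identity and dominated convergence,
\[
\|m_\ep-\bar u_\ep(t_\ep)\|\to0,\qquad\|m_\ep\|^2\to\int e^{-2\gamma\tau|k|^{d+1}}|\hat f(k)|^2\frac{dk}{(2\pi)^d}.
\]
The evolution is unitary and preserves the functions supported in $\C$. Hence, for deterministic $g$,
\[
\E\|u_\ep(t_\ep)-\rho g\|^2=\theta\big(\|f_\ep\|^2-\|m_\ep\|^2+\|g-m_\ep\|^2\big),
\]
and both limits follow.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{p.weak}}\label{s.app}

The plan of this appendix comes from~\cite{BDH}: matrix concentration and Fourier restriction give $\ell^p$ bounds on the resolvent, these bounds make its entries concentrate, and concentration closes an equation for its mean. We write $X\lesssim X'$ for $X\le C\ell^{C'}X'$, where the exponent $C'$ depends only on $d$. In particular $\log(1/\delta)\lesssim1$. The number $\beta$ is chosen small in terms of the finitely many exponents which occur. We use repeatedly that $\|R\|\le C\delta^{-2}$ and $R(x,y)=R(y,x)$.

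\medskip
\emph{Step 1. Bounds on the resolvent.} We show that, for each $x_0$, outside an event of probability $O(\delta^m)$ for every $m$,
\begin{equation}\label{e.lp}
\|R(\cdot,x_0)\|_{\ell^\infty}\lesssim1,\qquad\|R(\cdot,x_0)\|_{\ell^4}\lesssim\delta^{-1/4}.
\end{equation}
The same bounds then hold in every $L^p(\P)$. The proof does not use stationarity, so it remains valid if a deterministic symmetric set of entries of $W$ is replaced by zero.

Set $\eta_0:=\delta^2\ell^{4d+6}$, and let $P$ be the convolution operator with symbol $|h_\delta-i\eta_0|^{-1/2}$. For $|t|\le c$ and small $\delta$, the level sets $\{h_\delta=t\}$ are uniformly smooth and uniformly curved. Since $6/5\le2(d+1)/(d+3)$, the Stein--Tomas theorem~\cite[Chapter IX]{St} gives
\[
\int_{\{h_\delta=t\}}|\hat f|^2\le C\|f\|^2_{\ell^{6/5}}.
\]
(To pass from $\R^d$ to $\Zd$, place a narrow bump function at each lattice point.) The coarea formula yields $\|Pf\|^2\le C\log(1/\delta)\|f\|^2_{\ell^{6/5}}$. We also have $\|P\|\le\eta_0^{-1/2}$. By duality and interpolation between $\ell^2$ and $\ell^6$,
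\begin{equation}\label{e.P}
\|P\indc_{\{x\}}\|^2\le C\log(1/\delta),\qquad\|P\|_{\ell^2\to\ell^4}\lesssim\delta^{-1/4}.
\end{equation}

By~\eqref{e.CT} and the resolvent identity, deleting the entries of $W$ with an index outside $B_{\delta^{-3}}(x_0)$ changes $R(\cdot,x_0)$ by $O(\delta^m)$ in $\ell^2$, for every $m$. We assume in the rest of this step that this has been done.

Write $W=\sum W_{xy}$, where the sum is over the pairs $x\le y$ in lexicographic order and $W_{xy}$ keeps the entries $(x,y)$ and $(y,x)$. Sort the pairs according to $y-x$ and to $x$ modulo $7\ell$. There are at most $C\ell^{2d}$ classes. Within a class, the pairs are disjoint and the operators $W_{xy}$ are independent. By~\eqref{e.P},
\[
(PW_{xy}P)^2\le C\delta^2\ell^2\log(1/\delta)\,P\indc_{\{x,y\}}P .
\]
The sum of the right-hand sides over a class has norm at most $C\ell^{-4d-4}\log(1/\delta)$. All these operators act on a deterministic subspace of dimension at most $C\delta^{-3d}$. We apply~\eqref{e.tropp} to each class with $t=\ell^{-2d-1}$. Outside an event of the announced probability, we obtain
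\[
\|PWP\|\le C\ell^{-1}\le\tfrac12 .
\]
The operator $P(h_\delta-i\eta_0)P$ is unitary. So on this event $R_*:=(h_\delta+W-i\eta_0)^{-1}$ has the form $PJ_*P$ with $\|J_*\|\le2$. With $s:=\delta^2w-i\eta_0$, the resolvent identity gives
\[
R=R_*+sR_*^2+s^2R_*RR_*=PJP,\qquad\|J\|\le2+4|s|\eta_0^{-1}+4|s|^2\eta_0^{-1}\|R\|\lesssim1 .
\]
Now~\eqref{e.lp} follows from~\eqref{e.P}.

\medskip
\emph{Step 2. Concentration of the entries.} Let $W^z$ and $R^z$ be obtained by resampling $\mathbf b_z$. From $R-R^z=R(W^z-W)R^z$ and (b), we get
\[
|R(x,y)-R^z(x,y)|^2\lesssim\delta^2\sum_{z'\in B_{4\ell}(z)}\big(|R(x,z')|^4+|R^z(z',y)|^4\big).
\]
The operators $R^z$ and $R$ have the same law. By~\eqref{e.ES} and~\eqref{e.lp}, the mean $\bar R:=\E[R]$ satisfies
\begin{equation}\label{e.var}
|\bar R(x,y)|\lesssim1,\qquad\|R(x,y)-\bar R(x,y)\|_2\lesssim\delta^{1/2}.
\end{equation}

\medskip
\emph{Step 3. The self-consistent equation.} Fix $q\in[-\pi,\pi]^d$ and let $\psi:=R\pw_q$. Then $\|\psi\|_*\le C\delta^{-2}$, $\E[\psi(z)]=e^{iq\cdot z}\hat R(q)$, and
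\begin{equation}\label{e.mean}
(h_\delta(q)-\delta^2w)\hat R(q)+\E[W\psi(0)]=1 .
\end{equation}
For $j=1,2$, let $W_j$ keep the entries of $W$ with both indices in $B_{8j\ell}$. Let $R_j$ be the resolvent with $W-W_j$ in place of $W$, and let $\psi_j:=R_j\pw_q$. Then
\[
R_j-R=R_jW_jR,\qquad\psi_j-\psi=R_jW_j\psi .
\]
By Step 1 and the Cauchy--Schwarz inequality,
\begin{equation}\label{e.cavity}
\|R_1(x,y)-R(x,y)\|_2\lesssim\delta,\qquad\|\psi_2(z)-\psi(z)\|_1\lesssim\delta^{-1}.
\end{equation}
By (b), the centered row $W(0,\cdot)$ is independent of $W-W_1$. Hence $\E[W\psi_1(0)]=0$, and
\[
\E[W\psi(0)]=-\sum_{x,y,z}\E\big[W(0,x)R_1(x,y)W_1(y,z)\psi(z)\big].
\]
The number of nonzero terms is $\lesssim1$. We modify them as follows.
\begin{itemize}
\item We replace $R_1$ by $\bar R$. By~\eqref{e.var} and~\eqref{e.cavity}, the error is $\lesssim\delta^2\cdot\delta^{1/2}\cdot\delta^{-2}=\delta^{1/2}$.
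\item We replace $\psi$ by $\psi_2$. By~\eqref{e.cavity}, the error is $\lesssim\delta$.
\item Since $\psi_2$ is independent of $W_1$, we may replace $\psi_2(z)$ by its expectation. We then replace $\E[\psi_2(z)]$ by $\E[\psi(z)]$, with an error $\lesssim\delta$.
\end{itemize}
Moreover $\E[W(0,x)W_1(y,z)]=\E[W(0,x)W(y,z)]$, again by independence. For small $\beta$, the identity~\eqref{e.mean} thus becomes
\begin{equation}\label{e.sce}
F_\delta(q)\hat R(q)=1+O(\delta^{1/3}),\qquad F_\delta:=h_\delta-\delta^2(w+\Theta_\delta),
\end{equation}
uniformly in $q$, where
\[
\Theta_\delta(q):=\delta^{-2}\sum_{x,y,z}\E[W(0,x)W(y,z)]\,\bar R(x,y)\,e^{iq\cdot z}.
\]

\medskip
\emph{Step 4. Passage to the limit.} The function $\delta^2\Theta_\delta$ is the symbol of $\E[W\bar RW]$. The operator $\bar R$ has nonnegative imaginary part, so $\Im\Theta_\delta\ge0$ and $\Im F_\delta\le-c\delta^2$. By~\eqref{e.var} and (c), $\|\Theta_\delta\|_{C^2}\lesssim1$, so $F_\delta\to h$ in $C^2$. In particular the set $\{|\Re F_\delta|\le t\}$ has measure at most $Ct$, and $\int|F_\delta|^{-1}\le C\log(1/\delta)$. By~\eqref{e.sce},
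\[
\bar R(x,0)=\int\frac{e^{iq\cdot x}}{F_\delta(q)}\frac{dq}{(2\pi)^d}+o(1),\qquad\text{uniformly in }x .
\]
Let $\alpha$ be a smooth cutoff equal to $1$ near $\{h=0\}$ and supported in an annulus where the radial derivative $\partial_rh$ does not vanish. On the support of $1-\alpha$ we have $1/F_\delta\to1/h$ uniformly. For the remaining part, take the logarithm with argument in $[-\pi,0]$ and integrate by parts:
\[
\int\frac{\alpha\,e^{iq\cdot x}}{F_\delta}\,dq=-\int\log F_\delta\;\operatorname{div}\Big(\frac q{|q|}\,\frac{\alpha\,e^{iq\cdot x}}{\partial_rF_\delta}\Big)\,dq .
\]
The functions $\log F_\delta$ are bounded in $L^2$ and converge almost everywhere to $\log(h-i0)$, hence also in $L^1$. The divergence converges uniformly and is bounded by $C\la x\ra$. The same argument applies to $h-i\eta$ as $\eta\downarrow0$ and gives the same limit. Therefore
\[
|\bar R(x,0)|\le C\la x\ra,\qquad\bar R(x,0)\longrightarrow\lim_{\eta\downarrow0}\int\frac{e^{iq\cdot x}}{h(q)-i\eta}\frac{dq}{(2\pi)^d}.
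\]
By (c) and dominated convergence, $\Theta_\delta(k_\delta)\to\Theta$. Taking $q=k_\delta$ in~\eqref{e.sce} and using $h_\delta(k_\delta)=o(\delta^2)$, we conclude that $\delta^2\hat R(k_\delta)\to-1/(w+\Theta)$. \qed

\end{document}
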